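\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\newcommand{\C}{\mathbf C}
\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\newcommand{\A}{\mathbf A}
\newcommand{\OO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cS}{\mathcal S}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fpb}{{\overline{\mathfrak p}}}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fs}{\mathfrak s}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\Nm}{{\rm Nm}}
\newcommand{\Lalg}{L^{\rm alg}(0,\chi)}

\begin{document}

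\title[Exact denominators of Eisenstein classes]{Exact denominators of Eisenstein cohomology classes for $\GL_2$ over imaginary quadratic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the denominators of Harder's degree one Eisenstein classes for $\GL_2$ over an imaginary quadratic field, allowing primes that are small compared with the weight, ramified in the field, or divide the conductor. At every split prime not dividing the conductor, including $2$ and $3$, the denominator is the numerator of a Hecke $L$-value, as Harder conjectured. At non-split primes this formula can fail, and we determine the power of $p$ by which it has to be corrected. For one explicit family of exceptional characters we obtain only a two-sided bound.
\end{abstract}

\maketitle

\section{Introduction}

Harder's Eisenstein classes \cite{Ha} are rational cohomology classes of arithmetic groups. In general they are not integral, and their denominators are expected to be special values of $L$-functions. The model is his theorem for $\SL_2(\Z)$: the denominator of the class of weight $k$ is the numerator of $\zeta(1-k)$, with no prime excluded (see \cite{BS}).

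We study this question for $\GL_2$ over an imaginary quadratic field $F$ of discriminant $-d$. Let $m\ge n\ge0$, and let $\phi=(\phi_1,\phi_2)$ be a pair of Hecke characters such that $\chi=\phi_1/\phi_2$ has infinity type $z^{m+2}\overline z^{-n}$. Let $\delta(\phi)$ be the denominator, at a place above $p$, of the class $[{\rm Eis}(\Psi^0_{\phi_f})]$ studied by Berger \cite{Be}. Harder conjectured that it is given by $\Lalg$. Berger \cite[Theorem 29]{Be} proves that $\Lalg$ divides $\delta(\phi)$ for a suitable $\phi$. He assumes that $p>\max\{3,m\}$ is unramified, that $p$ splits unless $m=n=0$, and that $\chi$ satisfies conditions on its conductor or root number.

We define a constant $\kappa(\phi)$ which, for given $F$ and $p$, depends only on $m$, $n$ and the restriction of $\phi$ to the units above $p$. With $\ord p=1$, our formula is
\begin{equation}\label{main}
\ord\delta(\phi)=\max\{0,\ \ord\Lalg-\kappa(\phi)\}.
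\end{equation}
We prove the inequality $\ge$ for all $F$, $p$ and $\phi$. We prove equality unless $\chi$ is \emph{exceptional}, that is, congruent to $1$ or $|\cdot|^2$, and also for many exceptional characters. Theorem \ref{thm} is the complete statement. If $p$ does not divide the conductor of $\chi$, the outcome is as follows.
\begin{itemize}
\item If $p$ splits, then $\kappa=0$ and \eqref{main} holds with no further hypothesis. So the denominator is the numerator of $\Lalg$.
\item If $p$ does not split, then $\kappa$ is read off from the coefficients of an explicit series (Proposition \ref{nonsplit}). For $m=n$ and $p$ inert, it vanishes for $m\le p^2+p-2$ and equals $2m/(p^2-1)+O(\log m)$ in general. For $m=n$ and $p$ ramified, it equals $\min_a\ord(a!(m-a)!)-m\ord\sqrt d$.
\item If $m=n$, the only case in which there is cuspidal cohomology, then \eqref{main} holds for every $p\ge5$.
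\end{itemize}
The correction cannot be omitted. For $F=\Q(i)$ and the unramified character of type $z^{12}$, the $3$-part of $\Lalg$ is $27$, whereas that of the denominator is $3$.

We fall short of an exact formula only when all of the following hold: $\chi$ is exceptional; $p$ is non-split or divides the conductor; and $\chi$ is unramified outside $p$ (or ramified at a single place outside $p$, if $F$ contains the $p$-th roots of unity). In that case we bound the excess over \eqref{main} by two Euler factors.

Here is an outline of the proof. We write $\Lalg$ times the Eisenstein cocycle as a sum over $F^2$ weighted by a Schwartz function. Its integral between two cusps is then a sum of products of two Eisenstein--Kronecker numbers, and $\kappa$ is the generic valuation of these products. For the lower bound we show that twisted toroidal integrals attain this valuation. We twist in a $\Z_\ell$-extension ramified at only one prime, which avoids all conditions on conductors and root numbers. For the upper bound we write the class as a sum of transfers of classes whose constant terms vanish at many cusps. If $p$ splits, the two primes above $p$ can serve as auxiliary primes in this argument, and this is how we reach the exceptional characters. If $p$ does not split, we compute $\kappa$ on the Lubin--Tate group.

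Upper bounds were previously obtained by K\"onig \cite{Ko}, for $\Q(i)$ and unramified $\chi$, and by Branchereau \cite{Br}, for level one and $m=n=0$. Combined with Berger's theorem, the latter gives equality at $p\nmid 2d$ for the fields of class number one with units $\pm1$. The relation between periods and Eisenstein--Kronecker numbers goes back to \cite{Sc}, \cite{It} and \cite{We}; see \cite{BCG} for general weights. Integrality of smoothed classes is studied in \cite{KS}, \cite{Fl} and \cite{Du}. We take the twisted toroidal integrals from \cite{Be}; over $\Q$, compare \cite{St}. Our non-vanishing theorem uses the method of Sinnott \cite{Si}, as adapted to elliptic curves by Lamplugh \cite{La}. For split $p\ge5$, class number one and conductor prime to $p$, such a theorem is proved in \cite{La} and, in all weights, by Tanaka \cite{Ta}. Divisibilities at inert primes were found by Katz \cite{K82}; see also \cite{BKY}. What we need there is the exact generic valuation in both weights.

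\section{Notation and Definitions}

\subsection{Basic notation}
Let $\OO$ be the ring of integers of $F\subset\C$, let $h$ be its class number, and let $\mu=\OO^*$ have order $w$. We write $\A=F_p\times\A^p$ for the \emph{finite} adeles of $F$, and $\varpi_v$ for a uniformizer of $F_v$. Fix an isomorphism $\C\cong\C_p$. Let $R\subset\C$ be the valuation ring of $\ord$, and $\fp$ the prime of $F$ below it.

We write $\cS(X)$ for the locally constant functions of compact support on $X$, and $1_X$ for a characteristic function. Haar measures give $\OO_v$ volume $1$. For a character $\lambda$ of $\OO_v^*$, let $\xi_\lambda\in\cS(F_v)$ be $1_{\OO_v}$ if $\lambda$ is trivial, and the extension of $\lambda$ by zero otherwise. Sums over ideles $t$ or $u$ run over representatives of the class group. We take these trivial at $p$ and at the finitely many other places under discussion.

Choose $\Omega$ such that $\C/\Omega\OO$ has a smooth model over $R\cap\overline\Q$ on which $dz$ generates the invariant differentials. The same then holds for $E_\fa=\C/\Omega\fa$ whenever $\fa$ is prime to $\fp$. A rational function on $E_\fa$ is \emph{integral} if its Gauss valuation along the special fibre is $\ge0$. Such a function is a power series over $R$ on each residue disc that contains no pole. The derivation $\partial=d/dz$ preserves integrality.

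\subsection{Hecke characters}\label{chars}
Throughout, $m\ge n\ge0$, and $\phi_1,\phi_2$ are algebraic Hecke characters of arbitrary conductors $\mathfrak M_1,\mathfrak M_2$ such that $\chi=\phi_1/\phi_2$ has $\chi_\infty(z)=z^{m+2}\overline z^{-n}$. Algebraic Hecke characters take unit values on finite ideles that are trivial at $p$. As in \cite{Be}, put
$$\Lalg=(m+1)!\,\Omega^{-m-n-2}(2\pi/\sqrt d)^n\,L(0,\chi).$$
This is non-zero because $m\ge n$. For $v\nmid p$, put $\chi(v)=\chi(\varpi_v)$ if $\chi$ is unramified at $v$, and $\chi(v)=0$ otherwise. Let
$$j(\chi)=\min_{v_1\ne v_2,\ v_i\nmid p}\ord\big((1-\chi(v_1))(1-\chi(v_2)\Nm(v_2)^2)\big).$$
We call $\chi$ \emph{exceptional} if, modulo the maximal ideal of $R$, either $\chi(v)\equiv1$ for almost all $v$, or $\chi(v)\Nm(v)^2\equiv1$ for almost all $v$. If $\chi$ is not exceptional, then $j(\chi)=0$.

Suppose that $\chi$ is exceptional and unramified above $p$. Evaluating it on rational integers shows that $p-1$ divides $m-n+2$ or $m-n-2$. For $m=n$ this forces $p\le3$.

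\subsection{Modules and cohomology}
Let $M$ be the space of complex polynomials that are homogeneous of degree $m$ in $X,Y$ and of degree $n$ in $\overline X,\overline Y$. An element $g\in\GL_2(\C)$ acts by the substitutions $(X,Y)\mapsto(X,Y)g$ and $(\overline X,\overline Y)\mapsto(\overline X,\overline Y)\overline g$, multiplied by the value of $z\overline z^{-n}\phi_{1,\infty}(z)^{-1}$ at $\det g$. For $0\le a\le m$ and $0\le b\le n$ we put $a'=m-a$ and $b'=n-b$. Let $M_R$ be the $R$-span of the vectors
\begin{equation}\label{basis}
\binom ma\binom nb X^aY^{a'}\overline X^{b'}\overline Y^{b}.
\end{equation}
This is the lattice used in Berger's theorem \cite[\S5.3]{Be}.

The group $\GL_2(\C)$ acts on $M$-valued forms on hyperbolic space $\{(\zeta,r)\in\C\times\mathbf R_{>0}\}$ by $g\eta=g.(g^{-1})^*\eta$. Let $\Gamma$ be an arithmetic group preserving $M_R$, and let $c\in\Q$. A closed $\Gamma$-invariant $1$-form is \emph{$c$-integral on $\Gamma$} if its class comes from $H^1(\Gamma,p^cM_R)$. Equivalently, it has a primitive $I$ with $\gamma I-I\in p^cM_R$ for all $\gamma\in\Gamma$. We use group cohomology throughout. For $p>3$ it agrees with the sheaf cohomology used in \cite{Be}.

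\subsection{Eisenstein--Kronecker numbers}
For $a,b\ge0$ and $f\in\cS(\A)$ define, by analytic continuation,
$$e_{a,b}(f)=a!\,\Omega^{-a-b-1}(2\pi/\sqrt d)^b\sum_{x\in F^*}f(x)\,\overline x^{\,b}x^{-a-1}|x|^{-s}\Big|_{s=0}.$$
Let $\widehat f$ be the Fourier transform for the alternating form $(x\overline y-\overline xy)/\sqrt{-d}$, for which $\widehat\OO$ is self-dual. Homogeneity and the functional equation \cite[\S1.1]{BK} give
\begin{equation}\label{hom}
e_{a,b}(f(\alpha\,\cdot))=\alpha^{a+1}\overline\alpha^{-b}e_{a,b}(f)\quad(\alpha\in F^*),\qquad e_{a,b}(f)=\pm e_{b,a}(\widehat f).
\end{equation}

Let $\pi A$ be the area of $E=E_\fa$, and let $\vartheta(z)=e^{-s_2z^2/2}\sigma(z)$ be its reduced theta function. Put $Z=\vartheta'/\vartheta$ and $P=-Z'=\wp+s_2$. The odd function $Z^*(z)=Z(z)-\overline z/A$ is periodic. Define $\varepsilon_{a,b}(z,U)=(-\partial_z)^a\varepsilon_{0,b}(z,U)$ by
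\begin{equation}\label{gen}
\begin{split}
\frac1W+\sum_{b\ge0}\varepsilon_{0,b}(z,U)\frac{(-W)^b}{b!}&=\frac{e^{-UW}\vartheta(z+W)}{\vartheta(z)\vartheta(W)}\\
&=\frac1{\vartheta(W)}\exp\Big((Z(z)-U)W-\sum_{i\ge2}P^{(i-2)}(z)\frac{W^i}{i!}\Big),
\end{split}
\end{equation}
and put $e_{a,b}(z)=\varepsilon_{a,b}(z,\overline z/A)$. By \cite[Theorem 1.17]{BK},
$$e_{a,b}(1_{x+\widehat\fa})=\Nm(\fa)^b\,e_{a,b}(\Omega x)\quad(x\in F-\fa),\qquad e_{a,0}(1_{\widehat\fa})=(-\partial)^a(Z-1/z)\big|_{z=0}.$$
The second expression in \eqref{gen} shows that $\varepsilon_{a,b}$ is a polynomial in $Z(z)-U$ whose coefficients are regular on $E-\{0\}$. The first shows that
\begin{equation}\label{polar}
\varepsilon_{a,b}(z,U)-a!\,U^bz^{-a-1}\in\C[[z]][U].
\end{equation}
For $0\neq\alpha\in\OO$, the function $Z^*(\alpha z)-\overline\alpha Z^*(z)$ is rational. In a smooth Weierstrass model over $R$, with the usual coefficient $a_1$, the addition formula reads
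\begin{equation}\label{add}
Z^*(y+y')-Z^*(y)-Z^*(y')=a_1/2+(\text{slope of the line through $y$ and $y'$}).
\end{equation}
The slope lies in $R$ if $y$, $y'$ and $y+y'$ have non-zero reduction.

\section{Eisenstein cohomology}

\subsection{Eisenstein cocycles}
Put $\omega_s=r^s\,d\zeta\otimes(\zeta X+Y)^m\overline X^n$. This form is invariant under the matrices $n(\beta)=\left(\begin{smallmatrix}1&\beta\\0&1\end{smallmatrix}\right)$, and $\omega_0$ is Harder's boundary form, normalized as in \cite[Lemma 11]{Be}. For a non-zero row vector $\mathbf v$, put $\omega_{\mathbf v,s}=g^{-1}\omega_s$, where $g\in\SL_2(\C)$ has bottom row $\mathbf v$. Then $\omega_{\alpha\mathbf v,s}=\chi_\infty(\alpha)^{-1}|\alpha|^{-2s}\omega_{\mathbf v,s}$. For $\Phi\in\cS(\A^2)$ define
$$\cE(\Phi,s)=(m+1)!\,\Omega^{-m-n-2}(2\pi/\sqrt d)^n\sum_{\mathbf v\in F^2-\{0\}}\Phi(\mathbf v)\,\omega_{\mathbf v,s}.$$
Decomposing $\Phi$ under the centre writes this as a finite sum of Harder's Eisenstein series multiplied by entire functions of $s$. By \cite[Theorem 2]{Ha} it is therefore holomorphic at $s=0$, and $\cE(\Phi)=\cE(\Phi,0)$ is closed.

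Let $g\in\GL_2(F)$ act on $\cS(\A^2)$ by $(g\Phi)(\mathbf v)=\phi_{1,\infty}(\det g)^{-1}\Phi(\mathbf vg)$. Then
\begin{equation}\label{equiv}
\cE(g\Phi)=g\,\cE(\Phi),\qquad \cE(\Phi(\alpha\,\cdot))=\chi_\infty(\alpha)\,\cE(\Phi)\quad(\alpha\in F^*).
\end{equation}
We also let $\epsilon\in\mu$ act by $\Phi\mapsto\chi_\infty(\epsilon)^{-1}\Phi(\epsilon\,\cdot)$. This action commutes with that of $\GL_2(F)$ and does not change $\cE(\Phi)$.

\subsection{Special vectors}\label{special}
We define $f_i=\bigotimes_v f_{i,v}\in\cS(\A)$ and $K_f=\prod_v K_v$ as follows. If $\chi_v$ is unramified, put $f_{1,v}=f_{2,v}=1_{\OO_v}$, and let $K_v$ consist of the $k\in\GL_2(\OO_v)$ with $\det k\equiv1\bmod\mathfrak M_1$. If $\chi_v$ is ramified, let $r_i$ be the exponent of $v$ in $\mathfrak M_i$ and put
$$f_{1,v}(x)=\xi_{\phi_{2,v}}(\varpi_v^{-r_1}x),\qquad f_{2,v}=\xi_{\phi_{1,v}^{-1}}.$$
In this case let $K_v$ consist of the $k\in\GL_2(\OO_v)$ whose first column is congruent to $\binom10$ modulo $\varpi_v^{r_1+r_2}$.

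Put $\Phi^\phi=f_1\otimes f_2$. The function $k\mapsto\phi_1(\det k)\Phi^\phi_v((0,1)k)$ on $\GL_2(\OO_v)$ is right $K_v$-invariant and transforms under $\phi$ on the left. It is the spherical vector of \cite[\S3.2]{Be} in the first case. In the second case it is the newvector defined there, since it takes the value $1$ at $\left(\begin{smallmatrix}1&0\\ \varpi_v^{r_1}&1\end{smallmatrix}\right)$. The product of these functions is thus $\Psi^0_{\phi_f}$.

The components of the locally symmetric space of level $K_f$ are represented by the matrices $\gamma_u={\rm diag}(1,u)$, with $u\in\A^*$ trivial at $p$. Their groups are $\Gamma_u=\GL_2(F)\cap\gamma_uK_f\gamma_u^{-1}$. Put
\begin{equation}\label{eta}
\Phi_u(x,y)=\sum_t\chi(t)f_1(tx)f_2(tuy),\qquad \eta_u=\frac1w\,\cE(\Phi_u).
\end{equation}
Each summand of $\Phi_u$ is invariant under $\Gamma_u\times\mu$. In $w^{-1}\cE(\Phi_u,s)$, the vectors on the line $F\mathbf v$ contribute $\omega_{\mathbf v,s}$ times the Tate integral $\int_{\A^*}\Phi^\phi(t\mathbf v\gamma_u)\chi(t)|t|^sd^*t$. At a primitive vector, the local Tate integral is $L_v(s,\chi)$ times the value of $\Phi_v^\phi$. Hence on the component of $\gamma_u$ we have
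$$\Lalg\,{\rm Eis}(\Psi^0_{\phi_f})=\phi_1(u)\,\eta_u.$$

The denominator $\delta(\phi)$ is the ideal of elements of $R$ that make ${\rm Eis}(\Psi^0_{\phi_f})$ $0$-integral on every component. Its intersection with the coefficient ring of \cite{Be} is the denominator defined there. Let $\nu$ be the largest $c$ such that each $\eta_u$ is $c$-integral on $\Gamma_u$. Then
\begin{equation}\label{nu}
\ord\delta(\phi)=\max\{0,\ \ord\Lalg-\nu\}.
\end{equation}

\subsection{Constant terms}
To the cusp $\fs=g\infty$ we attach the line $L_\fs=(0,F)g^{-1}$. We say that $\Phi$ is \emph{good at $\fs$} if it vanishes on $L_\fs\otimes\A$ and has integral zero on each coset of $L_\fs\otimes\A$. We use the same term for functions on $(\A^p)^2$.

\begin{lem}\label{good}
If $\Phi$ is good at $\fs$, then $\cE(\Phi,s)$ is rapidly decreasing at $\fs$, locally uniformly in $s$ away from its poles. In particular, each primitive $I$ of $\cE(\Phi)$ has a limit $I(\fs)$ in Siegel sets at $\fs$.
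\end{lem}

\begin{proof}
An Eisenstein series minus its constant term is rapidly decreasing, so we have to show that the constant term vanishes. We may assume that $\fs=\infty$ and ${\rm Re}(s)\gg0$. The vectors $(0,y)$ do not contribute. For $x\ne0$ we have $\omega_{(x,y),s}=n(-y/x)\omega_{(x,0),s}$. So the unipotent average of $\sum_y\Phi(x,y)\omega_{(x,y),s}$ unfolds to a multiple of $\int_\A\Phi(x,y)\,dy=0$.
\end{proof}

\section{Toroidal integral}

The following calculation is a version for Schwartz functions of those in \cite{Ko} and \cite[\S4.3]{Be}.

\begin{prop}\label{tor}
Suppose that $\Phi$ is good at $0$ and $\infty$. Then the coordinate of $\int_0^\infty\cE(\Phi)$ at the vector \eqref{basis} is $(-1)^b(e_{a,b}\otimes e_{a',b'})(\Phi)$.
\end{prop}

\begin{proof}
On the geodesic $\zeta=0$ one computes
$$\omega_{(x,y),s}=\frac{2\,\overline x\,\overline y\,r^{1+s}\,dr}{(|y|^2+|x|^2r^2)^{m+2+s}}\otimes(\overline xr^2X+\overline yY)^m(\overline y\overline X-\overline x\overline Y)^n.$$
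For $xy\ne0$, the relevant coordinate of its integral over $r>0$ is
$$(-1)^b\,\frac{\Gamma(a+1+\frac s2)\Gamma(a'+1+\frac s2)}{\Gamma(m+2+s)}\cdot\frac{\overline x^{\,b}}{x^{a+1}|x|^s}\cdot\frac{\overline y^{\,b'}}{y^{a'+1}|y|^s}.$$
For ${\rm Re}(s)\gg0$ we may integrate term by term. By Lemma \ref{good} the resulting identity continues to $s=0$.
\end{proof}

We also need a form of the twisting identity \cite[Lemma 8]{Be}. If $\theta$ is a character of $\OO_v^*$ of conductor $\varpi_v^k$ with $k\ge1$, then
\begin{equation}\label{twist}
\sum_{i\in(\OO_v/\varpi_v^k)^*}\theta(i)\,1_{\OO_v^2}(x,\,y+i\varpi_v^{-k}x)=\theta(-1)\,\xi_{\theta^{-1}}(x)\,\xi_\theta(\varpi_v^ky).
\end{equation}
Indeed, if $x$ is a unit, only $i\equiv-\varpi_v^ky/x$ contributes. Otherwise the characteristic function depends only on $i$ modulo $\varpi_v^{k-1}$, and the sum vanishes.

\section{Valuations of Eisenstein--Kronecker numbers}

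\subsection{The local constant}

\begin{defn}
A \emph{test function} is an $R$-valued $g\in\cS(\A^p)$ with $g(0)=0$ and $\int g=0$. For $0\ne f\in\cS(F_p)$, let $c(f;a,b)$ be the infimum of $\ord e_{a,b}(f\otimes g)$ over all test functions $g$. Put
$$\kappa=\kappa(\phi)=\min_{0\le a\le m,\ 0\le b\le n}\big(c(f_{1,p};a,b)+c(f_{2,p};a',b')\big).$$
\end{defn}

By \eqref{hom},
\begin{equation}\label{csym}
c(f(\alpha\,\cdot);a,b)=c(f;a,b)+\ord(\alpha^{a+1}\overline\alpha^{-b}),\qquad c(\widehat f;b,a)=c(f;a,b).
\end{equation}
Let $\fa$ be prime to $p$, put $E=E_\fa$, and let $\overline E$ be its reduction. We identify the non-zero cosets in $\A^p/\widehat\fa^p$ with the set $E'$ of non-zero torsion points of order prime to $p$.

\begin{lem}\label{approx}
The number $c=c(f;a,b)$ is rational. Put $H(y)=e_{a,b}(f\otimes1_y)$ for $y\in E'$, and fix $y_0\in E'$. There are a power $N$ of $p$ and a non-constant rational function $\rho$ on $\overline E$, regular outside $\overline E[p^\infty]$, such that $p^{-c}(H(Ny)-H(y_0))$ reduces to $\rho(y)$ for all $y\in E'$.
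\end{lem}

\begin{proof}
Let $\mathcal A$ be the ring of rational functions on $E$ with poles in $E[p^\infty]$. Its elements are bounded on $E'$, and their least valuation on $E'$ is their Gauss valuation. We have $Z^*(py)-pZ^*(y)\in\mathcal A$, and multiplication by $p$ permutes $E'$ with finite orbits. Hence $Z^*$ is bounded on $E'$. It follows that $Z^*(p^ky)$ differs on $E'$ from the element $Z^*(p^ky)-p^kZ^*(y)$ of $\mathcal A$ by $O(p^k)$.

By \eqref{hom}, for some $i$ the function $H(p^iy)$ is a non-trivial linear combination of the functions $e_{a,b}(y+\tau)$ with $\tau\in E[p^\infty]$. It therefore lies in $\mathcal A[Z^*]$. It is not constant, because $E'$ is dense in the complex torus and, by \eqref{polar}, $e_{a,b}$ is not real analytic at $0$. So $c_\fa=\inf\ord(H(y)-H(y_0))$ is finite. For a large power $N$ of $p$, the function $H(Ny)-H(y_0)$ agrees with an element of $\mathcal A$ modulo $p^{c_\fa+1}$. This element has Gauss valuation $c_\fa$, and its normalized reduction $\rho$ vanishes at $N^{-1}y_0$. Thus $\rho$ is not constant.

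Finally, $c_\fa$ is the infimum over the test functions invariant under $\widehat\fa^p$. By \eqref{hom} it does not change when $\fa$ is multiplied by an integer $p$-adically close to $1$. These multiples are cofinal, so $c_\fa=c$.
\end{proof}

\subsection{Split primes}
In this subsection $p$ splits, so that $F_p=F_\fp\times F_\fpb=\Q_p\times\Q_p$. We call $f\in\cS(\A)$ \emph{admissible} if its partial Fourier transform in the variable $x_\fp$ is $R$-valued and supported on $\Z_p\times\Z_p\times\A^p$. We define admissible functions on $\A^2$ in the same way; they are stable under $\GL_2(\OO_p)$. The next lemma is essentially the integrality of Katz's measure \cite{K76}. We give a direct proof, valid for all $p$.

\begin{lem}\label{katz}
Let $f$ be admissible. Assume that $f$ vanishes on $F_\fp\times\{0\}\times\{0\}$, and that its integral over $F_\fp\times\{x\}\times\A^p$ is zero for each $x\in F_\fpb$. Then $e_{a,b}(f)\in R$.
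\end{lem}

\begin{proof}
View $f$ as a function of finite support on $E=E_\fa$, where $\fa=\fpb^k\fb$ and $\fb$ is prime to $p$. For a function $\rho$ on $E$, put $(f*\rho)(z)=\sum_yf(y)\rho(z+y)$. Choose an isomorphism $T:\widehat E\to\widehat{\mathbf G}_m$ over $R$. It identifies $E[\fp^\infty]$ with $\mu_{p^\infty}$. Admissibility gives $\sum_{\tau\in\mu_{p^\infty}}f(x+\tau)\tau^i\in R$ for all $i$ and all $x$ of order prime to $\fp$. Expanding in $T-1$ on a general residue disc, we see that $f*$ preserves integrality.

Suppose first that $b=0$. The function $\rho=f*Z^*$ is rational, since $\sum f(y)=0$. By \eqref{add}, $\rho(z+x)-\rho(z)$ is integral for every torsion point $x$ of order prime to $p$. Suppose that $\rho$ is not integral. Then its normalized reduction is invariant under infinitely many translations, so it is a non-zero constant. Now average over a large finite subgroup of $E$ with trivial $\fpb$-part. This operation preserves integrality and fixes constants, but it kills $\rho$ by the second assumption. This is a contradiction, so $\rho$ is integral. By the first assumption $\rho$ has no pole in the residue disc of $0$. Hence $e_{a,0}(f)=(-\partial)^a\rho(0)\in R$.

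For general $b$, let $k\to\infty$ through multiples of $h$. The pairs $(E,dz)$ then differ only by unit factors in $dz$, so the estimates below are uniform in $k$. Write a point of the support of $f$ as $y=\tau+x+x'$. Here $x\in E[\fpb^k]$, the points $\tau\in E[\fp^\infty]$ and $x'\in E'\cup\{0\}$ have bounded order, and $x+x'\ne0$. Put $Z^*(0)=0$. By \eqref{add}, $Z^*(y)-Z^*(x)$ is bounded.

Put $\beta(x)=-p^kZ^*(x)$. If $x$ has order $p^i>2$, summing \eqref{add} over the pairs $(x,lx)$ with $1\le l\le p^i-2$ gives $p^iZ^*(x)\in R$. If $2x=0$, then $Z^*(x)=0$. So $\beta(x)\in R$. Replacing $W$ by $p^kW$ in \eqref{gen} now gives
$$p^{kb}e_{a,b}(y)=\beta(x)^be_{a,0}(y)+C(x)+O(p^k),$$
where $C(x)$ does not depend on $\tau$ or $x'$. The second assumption removes $C(x)$ from the sum over $y$. Therefore $e_{a,b}(f)=\Nm(\fb)^be_{a,0}(\beta^bf)+O(p^k)$, and the case $b=0$ applies to $\beta^bf$.
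\end{proof}

For a character $\lambda$ of $\Z_p^*$ of conductor $p^r$, let $G(\lambda)=\sum_{x\in(\Z/p^r)^*}\lambda(x)e^{2\pi ix/p^r}$, with $G(\lambda)=1$ if $r=0$.

\begin{prop}\label{split}
If $\chi$ is unramified at $\fp$, then $\kappa=0$. Otherwise, with $r_i$ the exponent of $\fp$ in $\mathfrak M_i$,
$$\kappa=\ord\big(G(\phi_{1,\fp}^{-1})G(\phi_{2,\fp})\big)-(m+2)r_1-(m+1)r_2.$$
\end{prop}

\begin{proof}
Let $\xi^\vee_\lambda\in\cS(\Q_p)$ have Fourier transform $\xi_\lambda$, and consider $f=\xi_\lambda^\vee\otimes\xi_{\lambda'}\in\cS(F_p)$. Lemma \ref{katz} gives $c(f;a,b)\ge0$. We claim that equality holds if $ab=0$. Since $\widehat f$ has the same shape as $f$, we may assume by \eqref{csym} that $b=0$.

For $y_1\in E'$ consider the integral rational function $(-\partial)^a\big(f*(Z^*(\cdot+y_1)-Z^*)\big)$. Its values at almost all points of $E'$ are of the form $e_{a,0}(f\otimes g)$ with $g$ a test function. In a suitable residue disc its polar part is, up to a unit, that of
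$$\Big(T\frac d{dT}\Big)^a\sum_{\tau\in\mu_{p^\infty}}\frac{\xi^\vee_\lambda(\tau)}{1-\tau T}=(\text{unit})\cdot\sum_{i\ge0}\xi_\lambda(i)\,i^aT^i.$$
The reduced coefficients of this series have $p$-power period and are not all zero. So the reduction has a pole at $T=1$. In particular it is non-zero, and the claim follows.

If $\lambda$ has conductor $p^r$, then $\xi_\lambda(x)$ is a unit times $G(\lambda)\xi^\vee_{\lambda^{-1}}(p^{-r}x)$. Suppose that $\chi$ is ramified at $\fp$. By \eqref{csym},
$$c(f_{1,p};a,b)+c(f_{2,p};a',b')\ge\ord\big(G(\phi_{1,\fp}^{-1})G(\phi_{2,\fp})\big)-(a+1)(r_1+r_2)-(a'+1)r_1+b\,r',$$
where $r'\ge0$ is the exponent by which $f_{1,\fpb}$ is rescaled. The right side is least at $(a,b)=(m,0)$, and there the claim gives equality. If $\chi$ is unramified at $\fp$, the same argument applies with only the last term present.
\end{proof}

Let $J\subset R$ be the ideal generated by the numbers $\alpha^{m+2}-1$ with $\alpha\in\Z_p^*$.

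\begin{lem}\label{staudt}
Assume that $w\mid m+2$, and put $B=e_{m+1,0}(1_{\widehat\OO})/w$. Then $R+RB=J^{-1}$. Moreover $e_{m+1,0}(1_{\widehat\fa})/w\equiv B\bmod R$ for all $\fa\supset\OO$ prime to $6p$.
\end{lem}

\begin{proof}
Take $\alpha\in\fpb-\fp$. The function $Z^*(\alpha z)-\overline\alpha Z^*(z)$ on $E_\OO$ has simple poles in distinct residue discs, with residues in $R$. By \eqref{add} it is integral up to a constant. Hence $\alpha P(\alpha z)-\overline\alpha P(z)$ is integral. Since $P$ is integral up to a constant and $\alpha-\overline\alpha$ is a unit, $P$ is integral. The congruence follows, because $\mu$ acts freely on the non-zero points of $\fa/\OO$ and fixes $\partial^mP$.

Rescale $\Omega$ by a unit so that $z=\log T$. Then $P-T/(T-1)^2\in R[[T-1]]$. So $wB\equiv\pm B_{m+2}/(m+2)\bmod R$, where $B_{m+2}$ is the Bernoulli number. As $p$ splits, either $p\nmid w$ or $p=w=2$. The first assertion is now von Staudt's theorem on the denominator of $B_k/2k$.
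\end{proof}

\subsection{Inert and ramified primes}
In this subsection $p$ does not split. Let $e$ be its ramification index and $q=\Nm(\fp)$, so that $q^e=p^2$. Let $\varpi$ be a uniformizer of $F_p$, with $\varpi=p$ if $e=1$. Write $c(a,b)=c(1_{\OO_p};a,b)$; by \eqref{csym} this is symmetric in $a$ and $b$. Define
$$\mathsf z=\sum_{i\in\Z}\varpi^{-i}x^{q^i},\qquad
\mathsf u=\begin{cases}\sum_{i\in\Z}p^{-i}x^{p^{2i-1}}&\text{if }e=1,\\[2pt] (\overline\varpi-\varpi)^{-1}\sum_{i\in\Z}\overline\varpi^{\,-i}x^{p^i}&\text{if }e=2.\end{cases}$$
These are the quasi-logarithms on the universal cover of a Lubin--Tate group (cf.\ \cite{SW}), although we do not use this interpretation.

We work with series $\sum a_rx^r$, $r\in\Z[1/p]$, that converge for the valuation $\ord_s=\min_r(\ord a_r+rs)$. For
\begin{equation}\label{range}
\frac1{e(q-1)}<s<\frac q{e(q-1)}
\end{equation}
the term $x$ dominates $\mathsf z$. So $\mathsf z^{-1}$ is given by a geometric series, which does not depend on $s$.

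\begin{prop}\label{nonsplit}
Write $\mathsf u^b\mathsf z^{-a-1}=\sum a_rx^r$. Then
$$c(a,b)=\ord(a!)+\min_{r<0}\ord a_r.$$
\end{prop}

\begin{proof}
Let $\mathcal G$ be the Lubin--Tate group with logarithm $\Lambda(t)=\sum_{i\ge0}\varpi^{-i}t^{q^i}$. The formal $\OO_p$-module $\widehat E$ has height one, so it is isomorphic to $\mathcal G$ over $R$. After rescaling $\Omega$ by a unit we may assume that $z=\Lambda(t)$. Put $Z_0(t)=Z(\Lambda(t))-1/t$.

\emph{Step 1: the series $Z_0$.} Let $D$ be the space of power series $g$ for which $g'$ and $g(t\oplus t')-g(t)-g(t')$ have bounded coefficients, taken modulo bounded series. By \cite[Theorem 5.3.3]{K81}, $\dim D$ is the height of the formal group, which is $2$. Fix $\alpha\in\OO-\Z$ prime to $p$. Substitution of $[\alpha]$ acts on $D$, and $\Lambda$ is an eigenvector with eigenvalue $\alpha$. By \eqref{add} and the rationality of $Z(\alpha z)-\overline\alpha Z(z)$, the series $Z_0$ lies in the $\overline\alpha$-eigenspace.

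Let $\overline{\mathcal G}$ be the conjugate of $\mathcal G$ over $\Q_p$, with logarithm $\overline\Lambda$. Modulo $\varpi$, the map $t\mapsto t^p$ (if $e=1$) or $t\mapsto t$ (if $e=2$) is a homomorphism $\mathcal G\to\overline{\mathcal G}$ that carries $[\alpha]$ to $[\overline\alpha]$. By Taylor's formula, $\overline\Lambda(g_1)-\overline\Lambda(g_2)$ is bounded whenever $g_1\equiv g_2\bmod\varpi$. So the $\overline\alpha$-eigenspace is spanned by
$$\Lambda^*(t)=p^{-1}\Lambda(t^p)\quad(e=1),\qquad\Lambda^*(t)=(\overline\varpi-\varpi)^{-1}\overline\Lambda(t)\quad(e=2).$$
Thus $Z_0-C\Lambda^*$ is bounded for some constant $C$.

\emph{Step 2: passage to the limit.} Put $H_k(y)=\varepsilon_{a,b}(p^ky,p^kZ(y))$. This is a rational function with poles in $E[p^k]$. As in Lemma \ref{approx}, $H_k(y)-e_{a,b}(p^ky)$ tends to $0$ uniformly on $E'$. Since $\overline E$ is supersingular, the function $\rho$ of that lemma has a pole at $0$. So for large $k$, the number $c(a,b)$ is the least valuation of a coefficient of negative index in the Laurent expansion of $H_k$ near $|t|=1$. Put $x=t^{p^{2k}}$. The expansion is valid for $0<\ord x<q/(e(q-1))$, since this annulus contains no point of $E[p^k]$.

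Fix a rational $s$ as in \eqref{range}, and let $k\to\infty$ in such a way that $(p/\varpi^e)^k\to1$. With respect to $\ord_s$ we have
$$z_k=p^k\Lambda(t)\to\mathsf z,\qquad U_k=p^kZ_0(t)\to C\mathsf u,\qquad p^k/t\to0.$$
The series $z_k$ maps the disc $\ord x\ge s$ into the disc $\ord z\ge s$. On the latter $\Lambda^{-1}$ is an isometry, so the power series in \eqref{polar} converge there. Therefore
$$H_k=a!\,U_k^bz_k^{-a-1}+(\text{a power series in }t)+o(1).$$
Convergence for $\ord_s$ implies uniform convergence of the coefficients of negative index. This proves the proposition with $C\mathsf u$ in place of $\mathsf u$.

\emph{Step 3: $C$ is a unit.} We have $c(0,1)=c(1,0)=0$, because $e_{1,0}=P$ is a Weierstrass coordinate plus a constant. So it suffices to show that $\min_{r<0}\ord a_r=0$ for the series $\mathsf u/\mathsf z$. Put $\mathsf u'=\mathsf u$ if $e=1$, and $\mathsf u'=\mathsf u-\mathsf z/(\overline\varpi-\varpi)$ if $e=2$. Replacing $\mathsf u$ by $\mathsf u'$ changes only $a_0$. For $s$ near the upper end of \eqref{range} the term $x^{1/p}$ dominates $\mathsf u'$, so $a_{1/p-1}$ is a unit. For $s=p/(p^2-1)$ we have $\ord_s(\mathsf u'/\mathsf z)=-1/(p+1)>-1/e$. As $a_r\in F_p$, this gives $\ord a_r\ge0$ for all $r<0$.
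\end{proof}

Only finitely many $a_r$ with $r<0$ have valuation below a given bound. So the proposition determines $\kappa$ by a finite calculation when $\chi$ is unramified at $p$. We record some closed forms. The first is a sharp generic form of the divisibility in \cite{K82}.

\begin{cor}\label{closed}
Assume that $\chi$ is unramified at $p$.

\emph{(a)} If $p$ is inert, then $c(0,0)=0$, and $c(a,0)=\lfloor(ap-1)/(p^2-1)\rfloor$ for $a\ge1$.

\emph{(b)} If $p$ is inert, then $\kappa\ge0$, with equality if $m\le2p-2$ or if $m=n\le p^2+p-2$. For $m=n$ we have $\kappa=2m/(p^2-1)+O(\log m)$.

\emph{(c)} If $p$ is ramified and $m-n<p-1$, then $\kappa=\min_a\ord(a!\,a'!)-n\ord\sqrt d$.
\end{cor}

\begin{proof}
We use repeatedly that $\ord a_r>\ord_s(\mathsf u^b\mathsf z^{-a-1})$ for $r<0$. This holds also at the endpoints of \eqref{range}.

(a) Take $s=q/(q-1)$. Up to terms of larger valuation, $\mathsf u^a/\mathsf z$ equals $\sum_{i\ge0}(-p)^ix^{a/p-1-i(q-1)/q}$. So $c(0,a)$ is the least integer $i\ge0$ exceeding $(ap-q)/(q-1)$.

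(b) The choice $s=p/(p^2-1)$ gives
$$c(a,b)\ge\ord(a!)-\Big\lfloor\frac{p(a+1)-b-1}{p^2-1}\Big\rfloor.$$
For $a\le b$ the right side is at least $\lfloor a/p\rfloor-\lfloor(a+1)/(p+1)\rfloor\ge0$. By symmetry, $c(a,b)\ge0$ for all $a,b$. For larger $s$ the dominant term is $x^{b/p-a-1}$, so $c(a,b)\le\ord(a!)$ if $b<p(a+1)$. This settles the case $m\le2p-2$. For $m=n$ put $i=\lfloor(m+1)/(p+1)\rfloor$. Then
$$\min_a\ord(a!\,a'!)-\frac{m+2}{p+1}\le\kappa\le2c(i,m-i)\le2\ord(i!),$$
which gives the remaining assertions.

(c) Put $\Delta=\ord\sqrt d=\ord(\overline\varpi-\varpi)$, and let $b\le a$. The dominant term is $(\overline\varpi-\varpi)^{-b}x^{b-a-1}$. Together with the choice $s=1/(2(p-1))$, this gives
$$-\tfrac12\big\lfloor\tfrac{a-b}{p-1}\big\rfloor\le c(a,b)-\ord(a!)+b\Delta\le0.$$
For each $a$ there is a $b$ with $b\le a$ and $b'\le a'$. For every such $b$ we obtain $c(a,b)+c(a',b')=\ord(a!\,a'!)-n\Delta$. In the remaining cases we may assume that $i=b'-a'>0$. By symmetry the sum is then at least
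$$\ord(a!\,a'!)-n\Delta+i\Delta-\tfrac12\big(\big\lceil\tfrac i{p-1}\big\rceil+\big\lfloor\tfrac i{p-1}\big\rfloor\big).$$
This is at least $\ord(a!\,a'!)-n\Delta$, since $\Delta=\frac12$ for odd $p$ and $\Delta\ge1$ for $p=2$.
\end{proof}

\subsection{Non-vanishing modulo $p$}
Now $p$ is arbitrary. Let $\fl$ be a split prime above a rational prime $\ell\nmid6ph$, and identify $\OO_\fl$ with $\Z_\ell$. The projection $\widehat\OO^*\to\OO_\fl^*\to1+\ell\Z_\ell$ extends uniquely to a homomorphism $\langle\cdot\rangle$ on $\A^*/F^*$. Through it we regard the finite order characters $\theta$ of $1+\ell\Z_\ell$ as Hecke characters.

\begin{prop}\label{nonvan}
Let $f=f_p\otimes1_{\OO_\fl}\otimes g\ne0$, where $g$ is $R$-valued, takes some unit value, and satisfies $g(0)=0=\int g$. Let $\lambda$ be a Hecke character of type $z^{a+1}\overline z^{-b}$ such that $f(\epsilon x)=\lambda(\epsilon)^{-1}f(x)$ for $\epsilon\in\widehat\OO^*$. Put $f_\theta=f_p\otimes\xi_{\theta^{-1}}\otimes g$. Then, for all but finitely many $\theta$, the number
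$$\mathcal L(f,\lambda,\theta)=\frac1w\sum_t(\lambda\theta)(t)\,e_{a,b}(f_\theta(t\,\cdot))$$
has valuation $c=c(f_p;a,b)$.
\end{prop}

\begin{proof}
Choose $\fa$ prime to $p\fl$ such that all the $g(t\,\cdot)$ are invariant under $\fa$. Put $E=E_\fa$, and identify $\Q_\ell/\Z_\ell$ with $\overline E[\fl^\infty]$. By \eqref{hom}, the function
$$x\longmapsto p^{-c}\lambda(t)\,e_{a,b}(f_p\otimes1_{x+\Z_\ell}\otimes g(t\,\cdot))$$
is invariant under $\mu$. By Lemma \ref{approx} it reduces to $\rho_t(N^{-1}x)$, where $\rho_t$ is a non-trivial combination of translates of $\rho$ by points of order prime to $p\fl$. These translates have disjoint sets of poles. So $\rho_t$ is not constant, and its poles have order prime to $\fl$.

Let $\Sigma$ be the family of elements $\sigma=N^{-1}\omega\langle t\rangle\in\Z_\ell^*$, where $\omega$ runs over representatives of $\mu_{\ell-1}/\mu$. Put $\rho_\sigma=\rho_t$. No quotient of two different members of $\Sigma$ lies in $F$. Indeed, suppose that $\omega\langle t\rangle=\beta\,\omega'\langle t'\rangle$ with $\beta\in F$, and let $\alpha$ generate the ideal of $(t/t')^h$. Then $\alpha\beta^h$ is a root of unity, so the ideal of $t/t'$ is principal. Hence $t=t'$ and $\omega/\omega'\in\mu$.

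Let $\theta$ have conductor $\fl^k$ with $k\ge2$. The sum defining $\mathcal L$ does not depend on the representatives $t$, so we may multiply each of them by $\ell^k$ at $\fl$. We find that $p^{-c}\mathcal L$ lies in $R$ and reduces, up to a non-zero factor, to
$$S(\theta)=\sum_{y\in(1+\ell\Z)/(1+\ell^k\Z)}\theta(y)^{-1}G(y\ell^{-k}),\qquad\text{where}\quad G(x)=\sum_{\sigma\in\Sigma}\rho_\sigma(\sigma x).$$

Choose a finite field $\mathbf F_Q\supset\mu_\ell$ over which $\overline E$, its $\OO$-action, the $\rho_\sigma$ and the points of $\overline E[\fl]$ are defined. Let $\ell^j\,\|\,Q-1$. Frobenius acts on $\overline E[\fl^\infty]$ by some $\varphi\in1+\ell\Z_\ell$, so $S(\theta)^Q=\theta^Q(\varphi)S(\theta^Q)$.

Suppose that $S(\theta)=0$ and $k\ge2j$. Then $S(\theta\theta')=0$ for every $\theta'$ trivial on $1+\ell^{k-j}\Z_\ell$. By Fourier inversion, the part of $S(\theta)$ over each coset of this subgroup vanishes. With $\zeta=\theta(1+\ell^{k-j})\in\mu_{\ell^j}$ we obtain
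\begin{equation}\label{vanish}
\sum_\sigma\rho'_\sigma(\sigma x)=0\quad\text{for }x\in\ell^{-k}+\ell^{j-k}\Z_\ell,\qquad \rho'_\sigma=\sum_{i\bmod\ell^j}\zeta^{-i}\rho_\sigma(\cdot+\sigma i\ell^{-j}).
\end{equation}
Each $\rho'_\sigma$ is non-constant, again because the translates have disjoint sets of poles.

If $S(\theta)=0$ for infinitely many $\theta$, then \eqref{vanish} holds for a fixed $\zeta$ and infinitely many $k$. Let $V\subset\overline E^\Sigma$ be the Zariski closure of the group of points $(\sigma x)_\sigma$ with $x\in\Q_\ell/\Z_\ell$. It is an $\OO$-stable abelian subvariety. Let $V_0\subset V$ be the closure of the set of points occurring in \eqref{vanish}. Let $V_i$ be the set of points whose coset under the image of $\ell^{-i}\Z_\ell$ lies in $V_0$. The $V_i$ are closed, non-empty and decreasing, so they have a common point. Hence $V_0=V$, and $\sum_\sigma\rho'_\sigma\circ{\rm pr}_\sigma=0$ on $V$.

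The poles of $\rho'_\sigma\circ{\rm pr}_\sigma$ form a non-empty union of translates of the reduced identity component of $\ker({\rm pr}_\sigma|_V)$. For the poles to cancel, two indices $\sigma\ne\sigma'$ must give the same component. Then ${\rm pr}_{\sigma'}=\beta\circ{\rm pr}_\sigma$ for a quasi-isogeny $\beta$ of $\overline E$ that commutes with $\OO$. The field $F$ is its own centralizer in ${\rm End}(\overline E)\otimes\Q$, also in the supersingular case. So $\sigma'/\sigma=\beta\in F$, which we have excluded.
\end{proof}

\section{Bounding the denominator}

\subsection{The lower bound}

\begin{prop}\label{lower}
We have $\nu\le\kappa$.
\end{prop}

\begin{proof}
Fix $(a,b)$. We twist once to remove the constant terms at $0$ and $\infty$, and a second time in order to apply Proposition \ref{nonvan}.

Choose a prime $\fq\nmid6p\,\mathfrak M_1\mathfrak M_2$ of norm greater than $w+1$, and a non-trivial character $\psi$ of $(\OO/\fq)^*$. Define $f_1',f_2'$ by replacing the $\fq$-components of $f_1,f_2$ by $\xi_{\psi^{-1}}(x)$ and $\xi_\psi(\varpi_\fq y)$. We can choose $\psi$ so that $f_1'(\epsilon x)=\epsilon^{a+1}\overline\epsilon^{\,-b}f'_1(x)$ for $\epsilon\in\mu$. Then there is a Hecke character $\lambda_1$ of type $z^{a+1}\overline z^{-b}$ such that $\widehat\OO^*$ acts on $f'_1$ by $\lambda_1^{-1}$. The character $\lambda_2=\chi/\lambda_1$ has type $z^{a'+1}\overline z^{-b'}$ and is related to $f_2'$ in the same way. Choose $\fl$ as above, prime to $\fq\mathfrak M_1\mathfrak M_2$.

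Define $\Phi'_u$ by \eqref{eta}, using $f'_1$ and $f'_2$. By \eqref{twist} and strong approximation, $\Phi'_u$ is an $R$-linear combination of functions $n(\beta)\Phi_u$, with $\beta\in F$ integral at $p$ and $\fl$. So $w^{-1}\cE(\Phi'_u)$ is $\nu$-integral on $\SL_2(F)\cap\prod K'_v$, for some compact open subgroup $\prod K_v'$ of $\SL_2(\A)$ that fixes $\Phi'_u$ and has $K'_\fl=\SL_2(\OO_\fl)$.

Fix $k\ge2$. For $i\in\Z_\ell^*$, define $\Phi^i$ by replacing the $\fl$-component of $\Phi'_u$ by the characteristic function of the lattice
\begin{equation}\label{lattice}
\{x\in\Z_\ell,\ y+i\ell^{-k}x\in\Z_\ell\}=\{\ell^ky\in\Z_\ell,\ x+i^{-1}\ell^ky\in\ell^k\Z_\ell\}.
\end{equation}
Because of their $\fq$-component, the $\Phi^i$ are good at $0$ and $\infty$. Put $\eta^i=w^{-1}\cE(\Phi^i)$. The form $\eta^1$ is a unipotent translate of $w^{-1}\cE(\Phi_u')$. It is therefore $\nu$-integral on the group $\Gamma'$ of elements of $\SL_2(F)$ that fix $\Phi^1$ and lie in $K'_v$ for all $v\ne\fl$. Let $I$ be a primitive of $\eta^1$ with $\gamma I-I\in p^\nu M_R$ for $\gamma\in\Gamma'$.

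The two descriptions in \eqref{lattice} provide an upper unipotent $g$ and a lower unipotent $g'$ in $\SL_2(F)$ with $g\Phi^1=g'\Phi^1=\Phi^i$. We can take them in $K'_v$ for all $v\ne\fl$, and arbitrarily close to $1$ at $p$. Then $g^{-1}g'\in\Gamma'$, so the primitives $gI$ and $g'I$ of $\eta^i$ agree modulo $p^\nu M_R$. Since $g$ fixes $\infty$ and $g'$ fixes $0$,
$$\int_0^\infty\eta^i\equiv g.I(\infty)-g'.I(0)\equiv I(\infty)-I(0)\pmod{p^\nu M_R}.$$
Let $D(i)$ be the $(a,b)$-coordinate of the left side. We have shown that $D(i)\equiv D(1)\bmod p^\nu R$. Proposition \ref{tor} and \eqref{hom}, applied to the substitution $y\mapsto\epsilon^{-1}y$, show that $D(\epsilon i)=D(i)$ for $\epsilon\in\mu$. So, for $\theta$ of conductor $\fl^k$,
$$\frac1w\sum_{i\in(\Z/\ell^k)^*}\theta(i)D(i)=\sum_{i\in(\Z/\ell^k)^*/\mu}\theta(i)\big(D(i)-D(1)\big)\in p^\nu R.$$
Multiply by $(\lambda_2\theta^{-1})(u)$ and sum over $u$. By \eqref{twist} and Proposition \ref{tor}, the result is a unit times $\mathcal L(f'_1,\lambda_1,\theta)\,\mathcal L(f'_2,\lambda_2,\theta^{-1})$. For large $k$, Proposition \ref{nonvan} gives $\nu\le c(f_{1,p};a,b)+c(f_{2,p};a',b')$.
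\end{proof}

\subsection{The upper bound}
We say that a cusp $\fs'$ is a \emph{neighbour} of $\fs$ if $(\fs,\fs')=(g\infty,g0)$ for some $g\in\SL_2(F)\cap K_p$. Such a $g$ fixes $\Phi^\phi_p$ and $M_R$. We call a set $\mathcal C$ of cusps \emph{large} if it meets the orbit $K_p\infty$, and any two cusps in $\mathcal C\cap K_p\infty$ have a common neighbour in $\mathcal C$.

By weak approximation in the diagonal torus, being a neighbour is a local condition at $p$. Let $v\mid p$. If $\chi_v$ is unramified, then $K_v\cap\SL_2$ acts transitively on the pairs of points of $\mathbf P^1(F_v)$ with distinct reductions. Otherwise it acts transitively on $K_v\infty\times K_v0$. Hence every set of cusps that is dense in $\mathbf P^1(F_p)$ is large. If $\chi$ is unramified above $p$, it suffices that the set surject onto $\prod_{v\mid p}\mathbf P^1(\OO/v)$.

\begin{lem}\label{large}
Let $\Gamma\subset\GL_2(F)\cap K_p$ be an arithmetic group fixing $\cE(\Phi)$, and let $\mathcal C$ be a large $\Gamma$-stable set of cusps at which $\Phi$ is good. Assume that the integrals of $\cE(\Phi)$ between neighbours in $\mathcal C$ lie in $p^\kappa M_R$. Then $\cE(\Phi)$ is $\kappa$-integral on $\Gamma$.

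The assumption on the integrals holds if $\Phi=\Phi^\phi_p\otimes\Phi^p$, where $\Phi^p$ is $R$-valued and good at each cusp of $\mathcal C$.
\end{lem}

\begin{proof}
For $\fs\in\mathcal C\cap K_p\infty$, the class is represented by $\gamma\mapsto\int_\fs^{\gamma\fs}\cE(\Phi)$. Breaking the path at a common neighbour proves the first assertion.

For the second, we may move the two neighbours to $\infty$ and $0$. Then $\Phi^p$ is a function on a product of two finite sets of non-zero cosets, and its row and column sums vanish. So it is an $R$-linear combination of tensor products of test functions, and Proposition \ref{tor} applies.
\end{proof}

\begin{lem}\label{transfer}
Let $\Phi$ be invariant under $\Gamma_u\times\mu$. Assume that it has tensor factors $\Phi_{v_1},\Phi_{v_2}$ at two distinct places, with $\Phi_{v_1}(0)=0$ and $\int\Phi_{v_2}=0$. Assume also one of the following:

\emph{(a)} $v_1,v_2\nmid p$, and $\Phi=\Phi_p^\phi\otimes\Phi^p$ with $\Phi^p$ $R$-valued;

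\emph{(b)} $p$ splits, $\chi$ is unramified above $p$, $v_2=\fp$, and $\Phi$ is admissible.

\noindent Then $w^{-1}\cE(\Phi)$ is $\kappa$-integral on $\Gamma_u$.
\end{lem}

\begin{proof}
Partition the support of $\Phi_{v_1}$ into cosets $B_1$ of a small $\Gamma_u$-stable lattice. Partition the support of the Fourier transform of $\Phi_{v_2}$ into cosets $B_2$ in the same way. None of these cosets contains $0$. Cutting down the two factors accordingly gives $\Phi=\sum_B\Phi_B$, where $B=(B_1,B_2)$. The group $\Gamma_u\times\mu$ permutes the $\Phi_B$, and $\mu$ acts freely on the indices if the lattices are small. Hence
$$\frac1w\,\cE(\Phi)=\sum_{B\bmod\mu}\cE(\Phi_B).$$
Let $\Gamma_B\subset\Gamma_u$ be the stabilizer of the $\mu$-orbit of $B$. The right side is a sum of transfers of forms $\cE(\Phi_B)$ from $\Gamma_B$ to $\Gamma_u$. So it suffices to show that $\cE(\Phi_B)$ is $\kappa$-integral on $\Gamma_B$.

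Let $\mathcal C$ be the set of cusps $\fs$ such that $L_\fs\otimes F_{v_1}$ misses $B_1$ and the annihilator of $L_\fs\otimes F_{v_2}$ misses $B_2$. This set is stable under $\Gamma_B$, and $\Phi_B$ is good at its members. Each of the two conditions removes only a small disc from $\mathbf P^1(F_{v_i})$, so $\mathcal C$ is large by weak approximation. In case (a) we conclude by Lemma \ref{large}.

In case (b) we have $\kappa=0$. Move two neighbours in $\mathcal C$ to $\infty$ and $0$. The function $\Phi_B$ stays admissible. Its $v_1$-component and the Fourier transform of its $\fp$-component now vanish on both axes. So it is a sum of tensor products of functions that satisfy the hypotheses of Lemma \ref{katz}. By Proposition \ref{tor} the integral lies in $M_R$, and Lemma \ref{large} applies again.
\end{proof}

\begin{lem}\label{descent}
Let $\Phi=\Phi^\phi_p\otimes\Phi^p$ be invariant under $\Gamma_u\times\mu$, where $\Phi^p$ is $R$-valued and $\Phi^p(0)=0=\int\Phi^p$. Assume either that $p\nmid w$, or that $p=w=2$, $m=n=0$ and $\chi$ is unramified above $p$. Then $w^{-1}\cE(\Phi)$ is $\kappa$-integral on $\Gamma_u$.
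\end{lem}

\begin{proof}
We have $w^{-1}\cE(\Phi)=\cE(\Phi^\phi_p\otimes\Phi')$ for some $R$-valued $\Phi'$ with $\Phi'(0)=0=\int\Phi'$. In the first case take $\Phi'=\Phi^p/w$. In the second, restrict the even function $\Phi^p$ to a fundamental domain for $\pm1$.

Thus $\Phi'$ is an $R$-linear combination of functions $1_B-1_{B'}$, where $B,B'$ are non-zero cosets of a lattice in $(\A^p)^2$. Choose cusps $\fs\ne\fs'$ such that $L_\fs\otimes\A^p$ misses $B$ and $L_{\fs'}\otimes\A^p$ misses $B'$. Let $B''$ be a coset contained in both $B+L_\fs\otimes\A^p$ and $B'+L_{\fs'}\otimes\A^p$. Then $1_B-1_{B''}$ is good at $\fs$, and $1_{B''}-1_{B'}$ is good at $\fs'$. They remain good at all cusps that are close to $\fs$, respectively $\fs'$, at finitely many places outside $p$. So each is good at a large set of cusps.

Put $\Gamma^1=\Gamma_u\cap\SL_2(F)$. By Lemma \ref{large}, the form is $\kappa$-integral on a normal subgroup $\Gamma'\subset\Gamma^1$ defined by congruences outside $p$. Let $\overline M=M/p^\kappa M_R$. By strong approximation $\Gamma'$ and $\Gamma^1$ have the same $p$-adic closure, so they have the same invariants in $\overline M$. The kernel of $H^1(\Gamma^1,\overline M)\to H^1(\Gamma',\overline M)$ is therefore ${\rm Hom}(\Gamma^1/\Gamma',\overline M^{\Gamma'})$. If $v$ has residue characteristic $l\ne p$, then $K_v\cap\SL_2$ is either a pro-$l$ group or $\SL_2(\OO_v)$, and in both cases it is generated by pro-$l$ subgroups. So the kernel is zero, and the form is $\kappa$-integral on $\Gamma^1$.

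The index $[\Gamma_u:\Gamma^1]$ divides $w$, which settles the first case. In the second case, either $\Gamma_u=\Gamma^1$, or $\Gamma_u$ is generated by $\Gamma^1$ and ${\rm diag}(1,-1)$. We can choose the cocycle to vanish on this involution. This does not change its restriction to $\Gamma^1$, which acts trivially on $M$. The cocycle then has values in $p^\kappa M_R$ on all of $\Gamma_u$.
\end{proof}

\subsection{The denominator}

\begin{thm}\label{thm}
Let $F$ be any imaginary quadratic field, let $p$ be any prime, and let $\phi$ be as in Section \ref{chars}. Put $D=\ord\Lalg-\kappa(\phi)$. Then
$$\max\{0,D\}\le\ord\delta(\phi)\le\max\{0,D+j(\chi)\}.$$
Moreover
$$\delta(\phi)=R\cap p^{-\kappa(\phi)}\Lalg R$$
in each of the following cases:

\emph{(i)} $\chi$ is not exceptional;

\emph{(ii)} $\chi$ is ramified at two places outside $p$, or at one such place and $p\nmid w$;

\emph{(iii)} $p$ splits in $F$ and $\chi$ is unramified above $p$, in which case $\kappa(\phi)=0$.
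\end{thm}

\begin{proof}
The lower bound follows from \eqref{nu} and Proposition \ref{lower}.

Let $v_1,v_2$ realize the minimum $j(\chi)$. If $\chi$ is ramified at $v$, then $\Phi^\phi_v(0)=0=\int\Phi_v^\phi$. If $\chi$ is unramified at $v_1$, replace $\Phi^\phi_{v_1}$ by $1_{\OO_{v_1}^2}-1_{\varpi_{v_1}\OO_{v_1}^2}$. If it is unramified at $v_2$, replace $\Phi^\phi_{v_2}$ by $1_{\OO_{v_2}^2}-\Nm(v_2)^2\,1_{\varpi_{v_2}\OO_{v_2}^2}$. The form $\eta_u$ does not depend on the representatives $t$ in \eqref{eta}, so these changes multiply it by $(1-\chi(v_1))(1-\chi(v_2)\Nm(v_2)^2)$. Lemma \ref{transfer}(a) gives $\nu\ge\kappa-j(\chi)$. This proves the upper bound, case (i), and the first half of (ii). The second half of (ii) follows from Lemma \ref{descent}.

We turn to (iii), where $\kappa=0$ by Proposition \ref{split}. Choose a generator $\alpha$ of some power $\fp^k$, $k\ge1$, that is congruent to $1$ modulo the norm of the conductor of $\chi$. By \eqref{equiv} we have two operations, both of which preserve admissibility:
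\begin{enumerate}
\item[(A)] replacing the $\fp$-component by $1_{\Z_p^2}-p^{-2k}1_{p^{-k}\Z_p^2}$, which has integral zero, multiplies $\cE$ by $1-\alpha^m\overline\alpha^{\,-n-2}$;
\item[(B)] replacing the $\fpb$-component by $1_{\Z_p^2}-1_{p^k\Z_p^2}$, which vanishes at $0$, multiplies $\cE$ by $1-\alpha^n\overline\alpha^{\,-m-2}$.
\end{enumerate}
The first factor is a unit if $m>0$, and the second if $n>0$. So if $n>0$, Lemma \ref{transfer}(b) with $v_1=\fpb$ gives $\nu\ge0$. Suppose next that $n=0$ and that $\chi$ is ramified at some place $v_1$. Then $\nu\ge0$ follows from (A) and Lemma \ref{transfer}(b) if $m>0$, and from Lemma \ref{descent} if $m=0$.

It remains to treat $n=0$ with $\chi$ everywhere unramified. By (i) we may assume that $p\le3$ if $m=0$. For $\fa$ prime to $p$, let $\Phi_\fa$ be the characteristic function of $(\widehat\fa\times\widehat\fa)\gamma_u^{-1}$. With $\fa\supset\OO$ running over representatives of the class group that are prime to $6p$, we have
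\begin{equation}\label{sums}
\eta_u=\sum_\fa\chi(\fa)^{-1}\frac{\cE(\Phi_\fa)}w,\qquad\Lalg=\sum_\fa\chi(\fa)^{-1}\frac{e_{m+1,0}(1_{\widehat\fa})}w.
\end{equation}
We claim that $w^{-1}\cE(\Phi_\fa-\Phi_\fb)$ is $0$-integral on $\Gamma_u$ for all $\fa,\fb$ prime to $p$.

If $m>0$, it suffices to treat $\fb=\fa\fq$ with $\fq$ prime. This case follows from (A) and Lemma \ref{transfer}(b) with $v_1=\fq$.

If $m=0$, attach to a function $\Phi$ the pair $(\Phi(0),\int\Phi/\int\Phi_\OO)$. The pair of $\Phi_\fa-\Phi_\fb$ is $(0,\Nm(\fa)^{-2}-\Nm(\fb)^{-2})$, which lies in $24R\oplus24R$. For $\beta\in F^*$ prime to $p$, the function $\Phi_\OO(\beta\,\cdot)-\beta^2\Phi_\OO$ is killed by $\cE$ and has the pair $(1-\beta^2,\beta^2(\overline\beta^2-1))$. Taking $\beta$ close to $(5,1)$ and to $(1,5)$ in $\Z_p\times\Z_p$, we obtain generators of $24R\oplus24R$. So we can make the pair of $\Phi_\fa-\Phi_\fb$ zero without changing its image under $\cE$. Lemma \ref{descent} then proves the claim.

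Applied to $\fa=\OO$ and principal $\fb$, the claim shows that every element of $J$ makes $w^{-1}\cE(\Phi_\OO)$ $0$-integral. Put $S=\sum_\fa\chi(\fa)^{-1}\in R$. By \eqref{sums} and the claim, the class of $\eta_u$ is represented by a cocycle with values in $(R+SJ^{-1})M_R$. By \eqref{sums} and Lemma \ref{staudt},
$$R+SJ^{-1}=R+RSB=R+R\,\Lalg.$$
Hence $\min\{0,\ord\Lalg\}\le\nu\le0$, and \eqref{nu} completes the proof.
\end{proof}

\begin{rem}
Let $F=\Q(i)$ and $p=3$, and let $\chi$ be the unramified character of type $z^{12}$. Thus $m=10$ and $n=0$. Since $(1+i)^{12}\equiv-1\bmod3$, the character is not exceptional. Take $\Omega\OO$ to be the period lattice of $y^2=4x^3-4x$. The sum of the inverse twelfth powers of its non-zero elements is $2/53625$, so
$$\Lalg=\frac{2^7\cdot3^3\cdot7}{5\cdot13}.$$
Corollary \ref{closed}(a) gives $\kappa=2$, attained for instance at $a=5$. Therefore $\delta(\phi)=3R$. So both the uncorrected form of Harder's formula and the divisibility of \cite[Theorem 29]{Be} can fail at a small inert prime.
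\end{rem}

\end{document}
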